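\documentclass[oneside,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{externaltheorem}[lemma]{Theorem}
\numberwithin{equation}{section}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\E}{E}
\DeclareMathOperator{\K}{K}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\hgt}{ht}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\bd}{\mathbf d}
\newcommand{\B}{\mathrm B}
\newcommand{\F}{\mathrm F}
\newcommand{\FP}{\mathrm{FP}}
\newcommand{\tV}{\widetilde V}

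\title{The finiteness length of universal lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that $\SL_n(\ZZ[x_1,\dots,x_k])$ has a classifying space with finite $(n-2)$-skeleton, whatever the number of variables. For $k\geq1$ this bound is exact. The main ingredient concerns all Chevalley groups: the Volodin space of an irreducible root system of rank $\ell$ over any finitely generated commutative ring has finite $(\ell-1)$-skeleton up to homotopy.
\end{abstract}
\maketitle

\section{Introduction}
The solution of Serre's problem by D.~Quillen and A.~Suslin showed that projective modules over a polynomial ring do not feel the number of variables, see~\cite{Lam}. Suslin~\cite{Su77} found the same phenomenon for the unstable functor $\K_1$, and M.~Tulenbaev~\cite{Tu} for the linear unstable $\K_2$. The Horrocks theorem of A.~Lavrenov and S.~Sinchuk~\cite{LS} opened the way to other root systems, which were treated in~\cite{LSV2,Si}.

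These theorems have a group-theoretic meaning. Suslin's result implies that the \emph{universal lattice} $\SL_n(\ZZ[x_1,\dots,x_k])$ is finitely generated for $n\geq3$. Tulenbaev's result implies that it is finitely presented for $n\geq5$. The second implication rests on the presentations of Steinberg groups in bounded degree found by U.~Rehmann and C.~Soul\'e~\cite{RS}. A presentation of this kind is also a key step of~\cite{LS}, see \S~5.1 there.

A group is \emph{of type $\F_m$} if it has a classifying space with finite $m$-skeleton. For $m=1,2$ this means finite generation and finite presentability. The supremum of such $m$ is the \emph{finiteness length}. The homological version of $\F_m$ is denoted $\FP_m$. The group $\SL_n(\mathbb F_q[x])$ has finiteness length $n-2$. This is due to H.~Abels and P.~Abramenko for large $q$, see~\cite{Ab}, and in general is a case of the Rank Theorem~\cite{BW07,BKW}. K.-U.~Bux, A.~Mohammadi and K.~Wortman~\cite{BMW} proved that $\SL_n(\ZZ[x])$ is not of type $\FP_{n-1}$. For universal lattices with $k\geq1$ we know of no published positive result beyond finite presentability.

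Our main result determines the finiteness length for any number of variables.

\begin{theorem}\label{thm:main}
Let $\cO$ be a finite field or a ring of $S$-integers of a global field. For all $n\geq3$ and $k\geq0$ the group $\SL_n(\cO[x_1,\dots,x_k])$ is of type $\F_{n-2}$. If $k\geq1$ and $\cO$ is $\ZZ$ or a finite field, it is not of type $\FP_{n-1}$.
\end{theorem}

The higher analogue of the Steinberg group $\St(\Phi,R)$ is the \emph{Volodin space} $X(\Phi,R)$. It is glued from the classifying spaces of the standard unipotent subgroups, and its fundamental group is $\St(\Phi,R)$. The following theorem extends finite presentability of Steinberg groups to all dimensions below the rank.

\begin{theorem}\label{thm:vol}
Let $\Phi$ be a reduced irreducible root system of rank $\ell\geq2$ and $R$ a finitely generated commutative ring. Then $X(\Phi,R)$ is homotopy equivalent to a CW complex with finite $(\ell-1)$-skeleton.
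\end{theorem}

No regularity is required of $R$, and no primes need to be inverted. For every Chevalley group Theorem~\ref{thm:vol} reduces finiteness properties below the rank to a question of unstable K-theory, see Corollary~\ref{cor:crit}. We answer that question only in the linear case.

The proofs are organized as follows. To a vector $\xi$ we attach a quotient $Q_\xi$ of the chain complex of a Volodin space. It plays the role of the open hemisphere complexes of B.~Schulz~\cite{Sch}, although no building is available. In Section~\ref{sec:conn} we show that $Q_\xi$ has no homology below the rank, first for unipotent groups over arbitrary rings, and then for unipotent groups with polynomial entries of large bounded degree. In Section~\ref{sec:proof} we use this to push chains into a bounded part of an apartment. This works for a graded ring of Veronese type, and a simplicial resolution then gives Theorem~\ref{thm:vol}. The pushing combines the Morse theory of~\cite{BW11,BKW} with a compactness argument in the style of R.~Bieri and B.~Renz~\cite{BR}.

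To deduce Theorem~\ref{thm:main} we need early stability for polynomial rings, which is proved in Section~\ref{sec:stab}. The excision statement used there is modeled on the Steinberg pro-groups of~\cite{LSV1,Vo}, and the patching argument is Quillen's.

\section{Preliminaries}
Rings are commutative. A chain complex is \emph{$d$-connective} if its homology vanishes in degrees $<d$. We write $C(Y,Y')$ for the chains of a pair and $\widetilde C$ for augmented chains. Except in \S~\ref{sec:rad}, assertions about chains are meant for arbitrary local coefficients. We use three consequences of the Serre spectral sequence without reference. Connectivities add under products of pairs. Connectivity does not drop when a pair is pulled back along a fibration. If the fibration has connected fibers and a section, then the quotient of the pulled back complex by the section gains one degree of connectivity.

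\subsection{Finiteness conditions}
A connected space $Y$ is \emph{of type $\FP_m$} if the chain complex of its universal cover is equivalent to a complex of free $\ZZ[\pi_1Y]$-modules that are finitely generated in degrees $\leq m$. Given a family $(M_\lambda)$ of local systems, put
\[D(Y)=\mathrm{cone}\Big(C\big(Y;\textstyle\prod M_\lambda\big)\to\prod C(Y;M_\lambda)\Big).\]
By~\cite{Br}, $Y$ is of type $\FP_m$ if and only if $D(Y)$ is $(m+1)$-connective for all families. The same definition, with derived tensor products, and the same criterion apply to modules and to nonnegative complexes of modules.

\begin{lemma}\label{lem:cover}
Let $V\to Y$ be a connected regular covering with group $\Gamma$. If $Y$ is of type $\FP_m$ and the abelian groups $H_q(V;\ZZ)$, $q<m$, are finitely generated, then $\Gamma$ is of type $\FP_m$.
\end{lemma}
\begin{proof}
For a family of $\Gamma$-modules there is a spectral sequence $E^2_{pq}=H_pD(H_qV)\Rightarrow H_{p+q}D(Y)$. Suppose that $\Gamma$ is of type $\FP_{j-1}$, where $j\leq m$. Then so is every $\Gamma$-module finitely generated over $\ZZ$, hence $E^2_{pq}=0$ for $p<j$, $q<m$. Therefore $E^2_{j0}=E^\infty_{j0}=0$, and $\Gamma$ is of type $\FP_j$.
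\end{proof}

\subsection{Volodin spaces}
Let $\Phi$ be a reduced root system of rank $\ell$ spanning a Euclidean space $\EE$. Denote by $x_\alpha(a)$ the root elements of the simply connected Chevalley group. A \emph{net} in a ring $\Lambda$ is a family $\cA=(A_\alpha)_{\alpha\in\Phi}$ of additive subgroups such that $a^ib^j\in A_{i\alpha+j\beta}$ whenever $a\in A_\alpha$, $b\in A_\beta$, $\beta\neq-\alpha$, $i,j>0$ and $i\alpha+j\beta\in\Phi$. A ring, with or without $1$, is regarded as a constant net.

A \emph{root cone} is a convex cone generated by roots which is pointed, i.\,e.\ contains no line. For a root cone $\sigma$ let $U_\sigma=\prod_{\alpha\in\sigma\cap\Phi}x_\alpha(A_\alpha)$. This is a nilpotent group, and the coordinates of its elements are unique once $\Phi$ is ordered. The \emph{Volodin space} is the union of bar constructions
\[X=X(\Phi,\cA)=\bigcup\nolimits_\sigma\B U_\sigma .\]
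For a simplex $u=(u_1,\dots,u_p)$ let $\sigma(u)$ be the cone generated by the roots at which some $u_i$ has a nonzero coordinate. It is the least $\sigma$ with $u\in\B U_\sigma$, so it can only decrease on passing to faces.

\begin{lemma}\label{lem:join}
Let $\sigma\neq0$ and let $\partial_\sigma$ be the union of all $\B U_\tau$, $\tau\subsetneq\sigma$. The homotopy fiber of $\partial_\sigma\to\B U_\sigma$ is $(\dim\sigma-2)$-connected. Thus $C(\B U_\sigma,\partial_\sigma)$ is $(\dim\sigma)$-connective.
\end{lemma}
\begin{proof}
Let $\alpha_1,\dots,\alpha_r$ be the roots on the extremal rays of $\sigma$, so $r\geq\dim\sigma$. The corresponding coordinates $\chi_i$ give an epimorphism $U_\sigma\to\prod A_{\alpha_i}$, and $\partial_\sigma=\bigcup\B\ker\chi_i$. The preimage of $\partial_\sigma$ in the universal cover is covered by contractible pieces indexed by the cosets of these kernels. The nerve of this cover is the join of the $r$ nonempty sets $A_{\alpha_i}$.
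\end{proof}

For $\xi\in\EE$ let $X_\xi\subseteq X$ consist of the simplices $u$ with $\xi\notin\sigma(u)$, and put
\[Q_\xi(\Phi,\cA)=C(X,X_\xi).\]
We call $\xi$ \emph{full} for a root system if it lies in its span and is orthogonal to none of its irreducible components.

\subsection{Cells and their cores}
We identify the simplices of the Coxeter complex of $\Phi$ with the corresponding cones in $\EE$, and represent its vertices by vectors. For a root cone $\sigma$, the dual cone $\sigma^\vee$, its faces and $\sigma^\perp$ are subcomplexes. If $P$ is a convex subcomplex and $\eta\in\EE$, then the full subcomplex on the vertices $\omega\in P$ with $(\omega,\eta)<0$ is a deformation retract of $P\cap\{\eta<0\}$. So it is empty or contractible.

Let $\xi$ be full for $\Phi$. Consider the arrangement of walls of either the finite or the affine Weyl group. For an open cell $e$ let $\Phi_e$ be the set of roots of the walls containing $e$. Write $\Phi_e=\Phi'_e\sqcup\Phi^0_e$, where $\Phi^0_e$ is the union of the components orthogonal to $\xi$. Deleting all walls whose roots are orthogonal to $\xi$, we get a coarser arrangement. Let $\Theta(e)$ be its cell containing $e$. The next lemma replaces the depth function of~\cite{BW11}.

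\begin{lemma}\label{lem:core}
The cell $\Theta=\Theta(e)$ contains a unique cell $f$, the \emph{core} of $e$, which is a face of all cells in $\Theta$. The link of $f$ is the join of the Coxeter complexes of $\Phi'_f$ and $\Phi^0_f$, and the cells in $\Theta$ correspond to the simplices of the second factor, including the empty one. If $(\xi,-)$ is constant on $e$, then it is constant on $\Theta$ and $\xi$ is full for $\Phi'_f$.
\end{lemma}
\begin{proof}
In an irreducible system not orthogonal to $\xi$, the roots not orthogonal to $\xi$ span everything, as their span is invariant under all reflections. Hence $\Phi'_e$ is the set of roots of the walls containing $\Theta$, and $\Theta$ is open in the intersection of these walls. This gives the last assertion. It also follows that $\overline\Theta$ is pointed in the finite case and bounded in the affine case.

The reflection in a wall that meets $\Theta$ without containing it preserves the coarse arrangement, hence preserves $\Theta$. These reflections generate a finite group, which fixes a point of $\Theta$. The cell $f$ of this point lies on all such walls, and their roots form $\Phi^0_f$.
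\end{proof}

Notice that a face of $e$ has either the same core or a smaller value of $\dim\Theta$.

\begin{lemma}\label{lem:convex}
Let $P$ be a polyhedral cone whose largest linear subspace $L$ has dimension $d$, and let $\kappa$ be a pointed polyhedral cone. Then $C(P\setminus\kappa,L\setminus\kappa)$ is $d$-connective and $\widetilde C(P\setminus\kappa)$ is $(d-1)$-connective.
\end{lemma}
\begin{proof}
We may assume $\kappa\subseteq P$. If $0\neq c\in\kappa\cap L$, both sets are star-shaped about $-c$. Otherwise write $P=\bar P\times L$ and let $\bar\kappa\subseteq\bar P$ be the image of $\kappa$. The fibers of $\kappa\to\bar\kappa$ are compact and convex. Center them by a continuous section and expand radially. This identifies $P\setminus\kappa$ up to homotopy with $P\setminus(\bar\kappa\times0)$, that is, with the join of $L\setminus0\simeq S^{d-1}$ and $\bar P\setminus\bar\kappa$.
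\end{proof}

\subsection{Unstable K-groups}
If a group $\Gamma$ contains compatible copies of the $U_\sigma$, let $V(\Gamma)$ be the simplicial set of tuples $(g_0,\dots,g_p)$ in $\Gamma$ such that all $g_a^{-1}g_b$ lie in one $U_\sigma$. It is a covering of $X$ with group $\Gamma$. For the elementary group $\Gamma=\E(\Phi,R)$ we denote it by $V(\Phi,R)$. Its fundamental group $\K_2(\Phi,R)$ is central in $\St(\Phi,R)$ for irreducible $\Phi$ of rank $\geq3$, see~\cite{vdK,LSV1}.

Put $V_n(R)=V(\mathsf A_{n-1},R)$ and $\K_{i,n}(R)=\pi_{i-1}V_n(R)$ for $i\geq2$. The union $V_\infty(R)$ is equivalent to $\Omega(\B\E(R)^+)$, so its homotopy groups are Quillen's K-groups~\cite{Su81}.

\begin{externaltheorem}[Suslin~\cite{Su82}]\label{thm:suslin}
If $R$ has stable rank $r$, then $\K_{i,n}(R)\to\K_i(R)$ is surjective for $n\geq r+i-1$ and bijective for $n\geq r+i$.
\end{externaltheorem}

We need this only for fields ($r=1$) and Dedekind domains ($r\leq2$). Fields are counted among Dedekind domains.

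\begin{externaltheorem}[Suslin, see~\cite{Su77} and {\cite[Ch.~III, \S~3]{Lam}}]\label{thm:monic}
Let $R=\cO[x_1,\dots,x_k]$, where $\cO$ is a Dedekind domain. If $\mathrm{SK}_1(\cO)=1$, then $\SL_n(R)=\E_n(R)$ for $n\geq3$. If $k\geq1$, then every ideal of $R$ of height $\geq2$ contains a polynomial that is monic in $x_k$ after a change of variables.
\end{externaltheorem}

\section{A connectivity theorem for Volodin spaces}\label{sec:conn}

\subsection{Perturbation of \texorpdfstring{$\xi$}{xi}}
A \emph{cut} of $\xi$ is a vertex of the Coxeter complex orthogonal to $\xi$. If $\xi$ has no cuts, every root cone containing it has dimension $\ell$, so $Q_\xi$ is $\ell$-connective by Lemma~\ref{lem:join}. We reduce to this case by moving $\xi$ along roots.

Let $\alpha\in\Phi$ and let $\epsilon>0$ be small. A root cone $\sigma$ contains $\xi+\epsilon\alpha$ if and only if it contains $\xi$ and $\sigma^\vee$ contains no cut $\omega$ with $(\omega,\alpha)<0$. Hence $Q_{\xi+\epsilon\alpha}$ is a quotient of $Q_\xi$. Denote the kernel by $N_\alpha$. Both $N_\alpha$ and $N_{-\alpha}$ contain the subcomplex $N_0$ spanned by those $u$ for which $\xi\in\sigma(u)$ and $\alpha$ is not in the linear span of $\sigma(u)$.

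In the next two statements $\xi$ is full, and we make the following inductive assumption.
\begin{equation}\label{eq:ind}
Q_\xi(\Phi'_e,\cA)\text{ is $(\rk\Phi'_e)$-connective for every nonempty simplex }e\subseteq\xi^\perp .
\end{equation}

\begin{lemma}\label{lem:levi}
If $(\xi,\alpha)\neq0$, then $N_\alpha/N_0$ is $\ell$-connective.
\end{lemma}
\begin{proof}
Let $\Delta$ be the full subcomplex on the cuts $\omega$ with $(\omega,\alpha)<0$. If $\xi\in\sigma$, then $\sigma^\vee\cap\xi^\perp$ is a face of $\sigma^\vee$. So each of $\Delta\cap\sigma^\vee$ and $\Delta\cap\sigma^\perp$ is empty or contractible. Consequently $N_\alpha/N_0$ is quasi-isomorphic to the total complex spanned by
\[e\otimes u,\qquad\xi\in\sigma(u),\quad e\in\Delta,\quad e\subseteq\sigma(u)^\vee,\quad e\not\subseteq\sigma(u)^\perp .\]
Filter it by $\dim\Theta(e)$. The quotients split according to the core $f\in\Delta$ of $e$. Fix $f$ and put $\Psi=\Phi^0_f$.

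We first describe the simplices of $\Delta$ with core $f$. On $\overline\Theta$ we have $(\xi,-)=0$ and $(\alpha,-)\leq0$, since the wall of $\alpha$ belongs to the coarse arrangement. The pointed cone $\overline\Theta\cap\alpha^\perp$ is a full subcomplex containing no vertex of $f$. So it projects bijectively onto a pointed convex cone $\kappa$, which is a full subcomplex of the Coxeter complex of $\Psi$. By Lemma~\ref{lem:core} the simplices in question correspond to the simplices of that complex with no vertex in $\kappa$.

Let $X^f$ consist of the $u$ with $f\subseteq\sigma(u)^\vee$. The Levi projection
\[X^f\to X(\Phi_f)=X(\Phi'_f)\times X(\Psi),\qquad u\mapsto(u',u^0),\]
is a fibration with connected fibers, and the inclusion of $X(\Phi_f)$ is a section. For $u\in X^f$ the condition $\xi\in\sigma(u)$ means $\xi\in\sigma(u')$. The condition $e\subseteq\sigma(u)^\vee$ means that the simplex corresponding to $e$ lies in $\sigma(u^0)^\vee$.

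Filter further by $\tau=\sigma(u^0)$ and put $d=\rk\Psi-\dim\tau$. By~\eqref{eq:ind} and Lemma~\ref{lem:join}, the complex of pairs $(u',u^0)$ with $\xi\in\sigma(u')$ and $\sigma(u^0)=\tau$ is $(\rk\Phi_f-d)$-connective. The part of our layer with $u\in X(\Phi_f)$ is its product with $C(\tau^\vee\setminus\kappa,\tau^\perp\setminus\kappa)$. The quotient by this part is the product of its pullback to $X^f$, taken modulo the section, with $\widetilde C(\tau^\vee\setminus\kappa)$. Both are shifted by the number of vertices of $f$, which is $\ell-\rk\Phi_f$. By Lemma~\ref{lem:convex} both are $\ell$-connective.
\end{proof}

\begin{prop}\label{prop:step}
Let $(\xi,\alpha)>0$, let $\cA\subseteq\cA^+$ be nets in $\Lambda$, and let $y\in\Lambda^\times\cap A^+_\alpha$. Suppose that $y^{-j}a^i\in A_{i\beta-j\alpha}$ whenever $\beta\neq\pm\alpha$, $a\in A_\beta$, $i,j>0$ and $i\beta-j\alpha\in\Phi$. Then for $q<\ell$ and any coefficients on $X(\Phi,\cA^+)$, the kernel of
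\[H_qQ_\xi(\Phi,\cA)\to H_qQ_{\xi-\epsilon\alpha}(\Phi,\cA)\]
maps to zero in $H_qQ_\xi(\Phi,\cA^+)$.
\end{prop}
\begin{proof}
Put $Y=\bigcup X^\omega$ and $Y_0=\bigcup X(\Phi_\omega)$, where $\omega$ runs over the cuts with $(\omega,\alpha)<0$. Then $N_\alpha=C(Y,Y\cap X_\xi)$ and $N_0=C(Y_0,Y_0\cap X_\xi)$.

The element $g=x_{-\alpha}(y^{-1})$ lies in the unipotent radical of the parabolic subgroup of each such $\omega$. By our assumption, conjugation by $g^{\pm1}$ preserves $X^\omega$, and it does not change the Levi projection. So $g$ induces an automorphism $\gamma$ of the pair $(Y,Y\cap X_\xi)$. By Lemma~\ref{lem:levi} the map $\gamma\colon H_qN_0\to H_qN_\alpha$ is surjective, the coefficients on the source being pulled back along $\gamma$.

We claim that $\gamma|_{Y_0}$ is homotopic, as a map of pairs, to a map into $X(\Phi,\cA^+)_\xi$. Put $h=x_\alpha(-y)$ and take the standard homotopy from conjugation by $g$ to conjugation by $hg$. Let $u\in X(\Phi_\omega)$ and $\sigma=\sigma(u)$. Let $\hat\sigma$ be generated by $\alpha$ and the roots in $(\sigma\setminus0)+\mathbb R\alpha$. Projecting to $\omega^\perp$ along $\alpha$, we see that $\hat\sigma$ is pointed and that $\xi\in\hat\sigma$ implies $\xi\in\sigma$. On $u$ the homotopy takes place in $\B U_{\hat\sigma}(\cA^+)$, so it is a homotopy of pairs.

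Now $hg=wh^{-1}$, where $w=hgh$ represents the reflection $s_\alpha$. The function $(\omega,-)$ is nonpositive on the cone of $h^{-1}uh$. Hence $(s_\alpha\omega,-)$ is nonpositive on the cone of the conjugate of $u$ by $hg$. On the other hand,
\[(s_\alpha\omega,\xi)=-\frac{2(\omega,\alpha)(\alpha,\xi)}{(\alpha,\alpha)}>0 .\]
This proves the claim.

Thus $H_qN_\alpha$, and with it $H_qN_0$, maps to zero in $H_qQ_\xi(\Phi,\cA^+)$. By Lemma~\ref{lem:levi} applied to $-\alpha$, so does $H_qN_{-\alpha}$.
\end{proof}

\begin{corollary}\label{cor:const}
Let $A_\beta=\Lambda$ for positive roots and $A_\beta=0$ for negative ones. Then $Q_\xi(\Phi,\cA)$ is $\ell$-connective for every full dominant $\xi$.
\end{corollary}
\begin{proof}
We use induction on the rank, which provides~\eqref{eq:ind}, and then on the number of cuts. Suppose that $\xi$ has a cut. Then some simple root $\alpha$ with $(\xi,\alpha)>0$ is not orthogonal to all cuts. Otherwise the span of the cuts would be invariant under all simple reflections and would contain a component of $\Phi$. The vector $\xi-\epsilon\alpha$ is full, dominant and has fewer cuts. Apply Proposition~\ref{prop:step} with $y=1$ and $\cA^+=\cA$.
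\end{proof}

For a ring $R$ let $R^{\mathrm s}$ be the ring of sequences in $R$ modulo those that are eventually zero. Fix a non-zero-divisor $f\in R$. For a sequence $\lambda$ of positive integers put $I_\lambda=\bigcap_Nf^{N\lambda}R^{\mathrm s}$.

\begin{corollary}\label{cor:deep}
The complex $Q_\xi(\Phi,I_\lambda)$ is $\ell$-connective for every full $\xi$.
\end{corollary}
\begin{proof}
Choose simple roots making $\xi$ dominant and run the same induction for all $\lambda$ at once. A given cycle involves finitely many elements of $I_\lambda$. They are divisible by $f^{\nu^2\lambda}$ for some sequence $\nu\to\infty$. Put $\mu=\nu\lambda$ and $y=f^\mu$. Then the cycle is defined over $I_\mu$, we have $y\in I_\lambda$, and $y^{-1}I_\mu=I_\mu$ in $(R_f)^{\mathrm s}$. Apply Proposition~\ref{prop:step} to $I_\mu\subseteq I_\lambda$.
\end{proof}

\subsection{Polynomial entries of bounded degree}
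Fix simple roots $\Pi$ and a number $r$ of variables. Given nonnegative integers $\bd=(d_{\alpha,s})$, $\alpha\in\Pi$, $1\leq s\leq r$, extend them additively to all positive roots. Let $\cP(\bd)$ be the net
\[A_\beta=\{a\in\ZZ[x_1,\dots,x_r]\mid\deg_{x_s}a\leq d_{\beta,s}\text{ for all }s\}\ \text{ for }\beta>0,\qquad A_\beta=0\ \text{ for }\beta<0 .\]
Its Volodin space is $\B U(\bd)$ for a finitely generated nilpotent group $U(\bd)$. We write $\bd\geq c$ if all $d_{\alpha,s}\geq c$.

\begin{prop}\label{prop:serre}
There is $c$ such that $Q_\xi(\Phi,\cP(\bd))$ is $\ell$-connective for all $\bd\geq c$ and all full dominant $\xi$.
\end{prop}
\begin{proof}
There are finitely many root cones, so we may fix $\xi$. Suppose that $q<\ell$ and that $Q(\bd)=Q_\xi(\Phi,\cP(\bd))$ is $q$-connective for $\bd\geq c$. For such $\bd$ let $M(\bd)$ be its $q$th homology with coefficients in $\ZZ U(\bd)$. As the lowest homology of a pair of spaces of finite type, it is a finitely generated module. It suffices to show that $M(\bd)=0$ for $\bd\geq c'$, where $c'$ is large.

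Define $a_1,\dots,a_\ell\in\ZZ[x]$ by $a_j=(1+b_j)(1+xb_j)$, where $b_j=xa_1\cdots a_{j-1}$. They are monic and pairwise comaximal. Put $N=\sum\deg a_j$. For a monic $a\in\ZZ[x_s]$ and a nonempty $T\subseteq\Pi$, let $\mu_{a,T}$ be conjugation by the element of the adjoint torus on which the roots in $T$ equal $a$ and the other simple roots equal $1$. It embeds $U(\bd)$ into $U(\bd')$, where $\bd'$ is obtained by adding $\deg a$ to $d_{\alpha,s}$ for $\alpha\in T$. These maps commute and induce maps of the modules $M$.

\emph{Generation.} Suppose that $\bd\geq c$ and $d_{\alpha,s}\geq c+N$ for $\alpha\in T$. We claim that $M(\bd)$ is generated by the images of the maps $\mu_{a_j(x_s),T}$. Let $U_j\leq U(\bd)$ be the image of the $j$th map. The intersection of several $U_j$ is the image of the map for the product of the corresponding $a_j$. For every $\sigma$ the map
\[U_\sigma\to\prod\nolimits_jU_\sigma/(U_\sigma\cap U_j)\]
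is surjective. For a root subgroup this is the Chinese remainder theorem and division with remainder, and the general case follows along a central series. As in Lemma~\ref{lem:join}, the chains of $\B U_\sigma$ relative to $\bigcup_j\B(U_\sigma\cap U_j)$ are $\ell$-connective. By Mayer--Vietoris the same holds for $X$ and $X_\xi$ relative to their intersections with $Y=\bigcup_j\B U_j$. So $H_q(Y,Y\cap X_\xi)\to M(\bd)$ is surjective. The intersections of the $\B U_j$ contribute complexes $Q(\bd'')$ with $\bd''\geq c$, which are $q$-connective. The claim now follows from Mayer--Vietoris for $Y$.

\emph{Nilpotence.} Choose indices $j_1,\dots,j_r$, put $a=\prod_sa_{j_s}(x_s)$, and let $\mu$ be the composite of the maps $\mu_{a_{j_s}(x_s),\Pi}$. The colimit of $\cP(\bd)$ along $\mu$ is the net of those elements of $\ZZ[x_1,\dots,x_r,a^{-1}]$ whose degree in each $x_s$ is at most $d_{\beta,s}$. This ring contains, for each $s$, a unit of degree $1$ depending only on $x_s$, namely the ratio of the two factors of $a_{j_s}$. So a torus element conjugates the colimit to the net of Corollary~\ref{cor:const} over the ring of fractions of nonpositive degrees. Since $M(\bd)$ is finitely generated, it is killed by a power of $\mu$.

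Now let $\bd\geq c'$. For each $s$ apply the generation step with $T=\Pi$ as long as possible, and then with one-element sets $T$. It follows that $M(\bd)$ is generated by images of the finitely many modules $M(\bd_0)$ with all entries of $\bd_0$ in $[c,c+N)$. Every composite that occurs contains, for each $s$, at least $(c'-c)/N-1$ factors of the form $\mu_{a_j(x_s),\Pi}$. For large $c'$ it therefore contains a high power of one of the finitely many maps $\mu$, and so is zero.
\end{proof}

\section{An injectivity theorem for unstable K-groups}\label{sec:stab}
Throughout this section the root system is of type $\mathsf A$.

\subsection{Excision and patching}
Let $\Phi=\mathsf A_\ell$ and $1\leq i\leq\ell-2$, and abbreviate $X(\Phi,R)$ to $X(R)$. Let $I=\bigcap_Nf^NR^{\mathrm s}$ be an ideal as in Corollary~\ref{cor:deep}.

\begin{lemma}\label{lem:rel}
For a root cone $\sigma\neq0$ let $Z_\sigma\subseteq X(I)$ consist of the $u$ such that $\sigma(u)+\sigma$ is pointed. Then $C(X(I),Z_\sigma)$ is $(\ell+1-\dim\sigma)$-connective.
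\end{lemma}
\begin{proof}
Take a compact cross-section of $-\sigma$ and subdivide it by the hyperplanes spanned by roots. The complex $Q_\xi$ depends only on the open cell containing $\xi$. The cells lying in $\sigma(u)$ form a convex subcomplex, which is empty exactly when $u\in Z_\sigma$. So cellular cochains give an exact sequence
\[0\to C(X(I),Z_\sigma)\to\bigoplus_{0\text{-cells}}Q_\xi\to\dots\to\bigoplus_{(\dim\sigma-1)\text{-cells}}Q_\xi\to0 .\]
It remains to apply Corollary~\ref{cor:deep}.
\end{proof}

\begin{prop}\label{prop:exc}
Let $B\subseteq B'$ be rings containing $I$ as an ideal. The map from $X(B)$ to the homotopy pullback of $X(B/I)\to X(B'/I)\leftarrow X(B')$ is injective on $\pi_i$.
\end{prop}
\begin{proof}
Call a map \emph{good} if its cone is $\ell$-connective for all local systems on the target. Consider $p\colon X(B)\to X(B/I)$. For a union $Y$ of spaces $\B U_\sigma(B/I)$ let $\cF_Y$ be the homotopy fiber of $p^{-1}Y\to Y$. We show by induction on $Y$ that $X(I)\to\cF_Y$ is good. For a point this map is an equivalence.

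Suppose that $Y=Y_1\cup Y_2$ with smaller $Y_1,Y_2$. Then $\cF_Y$ is the homotopy colimit, over the contractible path space of $Y$, of copies of $\cF_{Y_1}$, $\cF_{Y_2}$, $\cF_{Y_1\cap Y_2}$ and good maps between them. In degrees $<\ell-1$ the homology of this diagram is locally constant, hence constant. In degree $\ell-1$ all its maps are surjective. By the spectral sequence of the homotopy colimit, each term maps to $\cF_Y$ by a good map.

Suppose that $Y=\B U_\sigma(B/I)$ and put $\partial=\partial_\sigma$. Then $p^{-1}Y$ is the union of $p^{-1}\partial$ and $\bigcup_{\tau\supseteq\sigma}\B(U_\sigma(B)U_\tau(I))$. The latter space is glued from fibrations over $Y$, and its fiber is $Z_\sigma$. Let $J$ be the homotopy fiber of $\partial\to Y$. We see that $\cF_Y$ is the homotopy pushout of $\mathcal E\leftarrow J\times Z_\sigma\to Z_\sigma$, where $\mathcal E\to J$ is a fibration with fiber $\cF_\partial$. Thus $C(\cF_Y,Z_\sigma)\simeq C(\mathcal E,J\times Z_\sigma)$. By Lemma~\ref{lem:rel} and induction, $C(\cF_\partial,Z_\sigma)$ is $(\ell+1-\dim\sigma)$-connective. By Lemma~\ref{lem:join}, $J$ is obtained from a point by attaching cells of dimension $\geq\dim\sigma-1$. Hence $\cF_\partial\to\cF_Y$ is good, which completes the induction.

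Let $\cF$ and $\cF'$ be the homotopy fibers of $p$ for $B$ and $B'$. By the above they are connected and $\cF\to\cF'$ is good. Taking coefficients in $\ZZ[\pi_1\cF']$, we see that $\pi_1\cF\to\pi_1\cF'$ is surjective with perfect kernel. This kernel is also solvable: it maps to the abelian group $\K_2(\Phi,B)$, and the kernel of that map is a subquotient of $\pi_2X(B/I)$. So it is trivial. By the Hurewicz theorem $\pi_i\cF\cong\pi_i\cF'$. Now compare the exact sequences of the two fibrations over $X(B/I)$.
\end{proof}

\begin{corollary}\label{cor:patch}
Let $A$ be a domain.
\begin{enumerate}
\item Let $f,g\in A$ be nonzero and comaximal. If $\eta\in\pi_iX(A)$ has null-homotopies over $A_f$ and $A_g$ which are homotopic over $A_{fg}$, then $\eta$ is trivial.
\item Let $\eta(t)\in\pi_iX(A[t])$. If the elements $c\in A$ such that $\eta$ is trivial over $A_c[t]$ generate the unit ideal, then $\eta(t)=\eta(0)$.
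\end{enumerate}
\end{corollary}
\begin{proof}
(1) Take $B=A^{\mathrm s}$ and $B'=B_f$. The element $g$ is invertible in $B/I$, since it is invertible modulo every power of $f$. So $\eta$ is trivial over $A^{\mathrm s}$ by Proposition~\ref{prop:exc}. But $A^{\mathrm s}$ is a filtered colimit of products of copies of $A$, and each of them retracts onto $A$.

(2) Suppose first that $\eta$ is trivial at $t=0$ and over $A_c[t]$. Form $I$ for the ring $A_c[t]$ and the element $t$, and take $B=A+I$, $B'=A_c+I$. Substitute the sequence $(t^m)_m\in I$ for $t$. Since $B'\to A_c$ splits, $\pi_i$ of the homotopy pullback embeds into $\pi_iX(A)\times\pi_iX(B')$. So the resulting class is trivial over $B$. Passing to a far term of the sequences, we find that $\eta(t^m)$ is trivial over $A+tA_c[t]=\bigcup_NA[t/c^N]$ for some $m\geq1$. Hence $\eta(c^{Nm})$ is trivial over $A$ for some $N$.

In general, apply this to $\eta(y+zt)\eta(y)^{-1}$ over $A[y,z]$. The set of $a\in A$ with $\eta(y+az)=\eta(y)$ over $A[y,z]$ is an ideal, and it contains a power of each $c$. So it contains $1$.
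\end{proof}

\subsection{Radical ideals}\label{sec:rad}
Call a ring $R$ \emph{stable} if for all $m\geq3$ one has $\SL_m(R)=\E_m(R)$ and the map $V_m(R)\to V_\infty(R)$ is $(m-2)$-connected. The following proof adapts the method of~\cite{Su82}. All chains in it have integer coefficients.

\begin{prop}\label{prop:rad}
If an ideal $J$ lies in the Jacobson radical of $R$ and $R/J$ is stable, then $R$ is stable.
\end{prop}
\begin{proof}
\emph{Step 1. Reformulation.} Matrices of determinant $1$ congruent to the identity modulo $J$ lie in $\E_m(R,J)$. Hence $\SL_m(R)=\E_m(R)$ for $m\geq3$, and $\K_{2,3}(R)\to\K_{2,3}(R/J)$ is surjective. The kernel of $\K_2(R)\to\K_2(R/J)$ is generated by Dennis--Stein symbols~\cite{SD}. So $\K_{2,3}(R)\to\K_2(R)$ is surjective.

Let $\Gamma_m$ be the preimage of $\SL_m(R)$ in the stable Steinberg group. For $m\geq3$ it is generated by root elements. For every $m$ it lies in the group generated by the root elements on any set of at least three indices containing $1,\dots,m$. In particular, renumbering the other indices fixes $\Gamma_m$, and $\Gamma_m$ acts on the row and column subgroups of another index through matrices.

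Put $\tV_m=V(\Gamma_m)$, formed with the cones of $\mathsf A_{m-1}$. For $m\geq3$ it is the connected covering of $V_m$ induced by the universal covering of $V_\infty$. For $m\geq4$ its fundamental group is abelian. By Whitehead's theorem, stability is equivalent to the following statement for all $m$:
\begin{equation}\label{eq:stab}
C(\tV_{m+1},\tV_m)\text{ is $(m-1)$-connective.}
\end{equation}
For $m\leq2$ it is automatic. All this applies to $R/J$ as well.

\emph{Step 2. The cover by columns.} For $x=(j,v)$ let $\tV_x\subseteq\tV_N$ be the full subcomplex on the elements whose $j$th column is $v$. These cover $\tV_N$, since each $U_\sigma$ fixes a basis vector. Let $W_N$ be the nerve, and $\tV_s$ the intersection belonging to a simplex $s$. The group $G_N$ generated by left translations and permutations of indices is transitive on simplices with $N-m$ vertices. For the standard one, given by the last $N-m$ columns of the identity, $\tV_s$ deformation retracts onto $\tV_m$. By Mayer--Vietoris,
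\begin{equation}\label{eq:T}
\mathrm{Tot}\bigoplus\nolimits_{s\in W_N}C(\tV_N,\tV_s)[\dim s]\ \simeq\ \widetilde C(W_N)\otimes C(\tV_N).
\end{equation}
Over $R/J$ each summand is $(N-2)$-connective, hence so is $\widetilde C(W_N(R/J))$.

An \emph{inflation} of a simplicial complex replaces each vertex by a nonempty set of copies. Its reduced homology is a sum of copies of the groups $\widetilde H_{*-|s|}(\mathrm{lk}\,s)$, where $s$ runs over the simplices including the empty one~\cite[\S~6]{BWW}. So inflations inherit the property that $\widetilde C(\mathrm{lk}\,s)$ is $(N-|s|-2)$-connective for all $s$. The link of $s$ in $W_N$ is an inflation of $W_{N-|s|}$. By induction on $N$, the complex $W_N(R/J)$ has this property. Fewer than $N$ columns can be completed to a matrix in $\SL_N(R)$ if and only if this is possible modulo $J$. Thus $W_N(R)$ has the same $(N-2)$-skeleton as an inflation of $W_N(R/J)$. We conclude that~\eqref{eq:T} is $(N-2)$-connective over $R$.

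\emph{Step 3. Homotopies.} Fix $m$, and let $\iota_a$ be the endomorphism of the stable Steinberg group given by the increasing injection of indices omitting $m+a$. Put $k=m+1$, $k'=m+2$, and
\[y_1=y_3=x_{k'k}(-1),\qquad y_2=x_{kk'}(1),\qquad w_j=y_1\cdots y_j .\]
Then $\iota_2(g)w_3=w_3\iota_1(g)$ for all $g$. The maps $g\mapsto\iota_2(g)w_j$ for consecutive $j$ are contiguous, i.\,e.\ the two images of a simplex together span a simplex. Indeed, view $\sigma$ as a partial order and double the index $k$ into incomparable indices $k,k'$. The resulting unipotent group contains $\iota_2(U_\sigma)$, is normalized by all $y_j$, and lies in some $U_\tau$ together with any one of them. The maps $g\mapsto w_j\iota_1(g)$ for consecutive $j$ are also contiguous, since $\iota_1(g)^{-1}y_j\iota_1(g)$ lies in the $k$th row or column subgroup.

Let $H$ be the sum of the three prism operators of the first kind minus the sum of the three of the second kind. The image of $\iota_2\iota_1=\iota_1\iota_1$ commutes with the $y_j$. Therefore
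\[\partial H+H\partial=\iota_1-\iota_2,\qquad H\iota_1=0,\qquad H\iota_a=\iota_{a+1}H\quad(a\geq2).\]
For a cycle $b_1$ of the pair $(\tV_{m+1},\tV_m)$ put $b_l=H^{l-1}b_1\in C(\tV_{m+l})$. By induction,
\begin{equation}\label{eq:b}
\partial b_l=\sum\nolimits_{a=1}^l(-1)^{a-1}\iota_ab_{l-1}\qquad(l\geq2).
\end{equation}
The same contiguities apply to the transpositions $(j\,N)$ and to the translations by $x_{jN}(a)$ and $x_{Nj}(a)$, which generate $G_N$ for $N\geq3$. So $G_N$ fixes the homotopy class of the inclusion $\tV_{N-1}\to\tV_N$.

\emph{Step 4. Induction.} Let $n\geq3$, $N=n+1$, and suppose that~\eqref{eq:stab} holds for $m<n$. Suppose that $q\leq n-2$ is minimal with $H_q(\tV_N,\tV_n)\neq0$. By Step~2, the term $E^1_{0,q}=\bigoplus_xH_q(\tV_N,\tV_x)$ of the spectral sequence of~\eqref{eq:T} is killed by differentials.

For $p\geq2$ the terms $E^1_{p,q+1-p}$ consist of permanent cycles. To see this, take the standard simplex, with set of positions $T=\{m+1,\dots,N\}$, where $m=n-p$. By our assumptions $H_{q+1-p}(\tV_N,\tV_{m+1})=0$, so every class is represented by a cycle $b_1$ as in Step~3. To a face $T'\ni m+1$ of $T$ assign the chain $b_{|T\setminus T'|+1}$, placed on the indices $\{1,\dots,m+1\}\cup(T\setminus T')$. To the other faces assign zero. By~\eqref{eq:b} the signed sum is a cycle of~\eqref{eq:T}: the terms with $a\geq2$ cancel, and every remaining term over a face $T'$ lies in $C(\tV_{T'})$. Consequently $d^1\colon E^1_{1,q}\to E^1_{0,q}$ is surjective.

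The group $H_{q-1}(\tV_n)$ is a quotient of $H_{q-1}(\tV_{n-1})$, so $G_n$ acts on it trivially. Hence the action of $G_N$ identifies every $H_{q-1}(\tV_x)$ with it canonically. The sum of the connecting maps $E^1_{0,q}\to H_{q-1}(\tV_n)$ kills the image of $d^1$, because the transposition $(n\,N)$ fixes $\tV_{n-1}$. So all connecting maps vanish.

By Step~3 the image of $H_q(\tV_x)$ in $H_q(\tV_N)$ does not depend on $x$. So all summands of $E^1_{0,q}$ are now the same quotient $M$ of $H_q(\tV_N)$. If $z$ is a $q$-cycle of $(\tV_N,\tV_{n-1})$, then $\partial z=\partial b_1$ for some $b_1\in C(\tV_n)$. The images of $z$ in $M$ at the two ends of the standard edge are $z-\iota_1b_1$ and $z-\iota_2b_1$, and they agree by~\eqref{eq:b}. So the sum map $E^1_{0,q}\to M$ also kills the image of $d^1$. Thus $M=0$, a contradiction.
\end{proof}

\subsection{Polynomial rings}
\begin{prop}\label{prop:early}
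Let $R=\cO[x_1,\dots,x_k]$, where $\cO$ is a Dedekind domain. Then $V_n(R)\to V_\infty(R)$ is $(n-2)$-connected for all $n\geq3$.
\end{prop}
\begin{proof}
Surjectivity on $\pi_i$ for $i\leq n-2$ follows from Theorem~\ref{thm:suslin} for $\cO$ and Quillen's isomorphism $\K_*(R)\cong\K_*(\cO)$~\cite{Qu}. We prove injectivity for $1\leq i\leq n-3$ by induction on $k$, for all $\cO$ and $n$ at once. The case $k=0$ is Theorem~\ref{thm:suslin}. For $k\geq1$ the inductive hypothesis covers polynomial rings in $k$ variables over fields. These are therefore stable, and we may assume that $\cO$ is not a field.

Let $\eta\in\pi_iV_n(R)\subseteq\pi_iX(R)$ be trivial in $V_\infty(R)$. Lift it to $\tilde\eta\in\pi_i\mathcal K(R)$, where $\mathcal K$ is the homotopy fiber of $V_n\to V_\infty$. The homotopy groups of all these functors commute with filtered colimits. By the field case, $\eta$ is trivial over $R_c$ for some $0\neq c\in\cO$.

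Let $\mathfrak p$ be one of the finitely many primes of $\cO$ containing $c$. By Proposition~\ref{prop:rad} the ring $(1+\mathfrak pR)^{-1}R$ is stable. So $\tilde\eta$ has a null-homotopy over $R_g$ for some $g\in1+\mathfrak pR$, and we may assume that $g$ is not a unit. The semilocalization $S$ of $R$ at the minimal primes of $g$ is a principal ideal domain, and $S_g$ is a field. By Theorem~\ref{thm:suslin} we have $\pi_i\mathcal K(S)=0$ and $\pi_{i+1}\mathcal K(S_g)=0$. Hence, for some $h$ outside the minimal primes of $g$, there is a null-homotopy over $R_h$ which is homotopic to the first one over $R_{gh}$. The ideal $\mathfrak a_{\mathfrak p}=(g,h)$ has height $\geq2$ or is the unit ideal.

Apply Theorem~\ref{thm:monic} to the product of the $\mathfrak a_{\mathfrak p}$. We may write $R=A[t]$, where $A$ is a polynomial ring over $\cO$ in $k-1$ variables and each $R/\mathfrak a_{\mathfrak p}$ is finite over $A$. As $\mathfrak p$ generates the unit ideal of $R/\mathfrak a_{\mathfrak p}$, lying over gives an element $c_{\mathfrak p}\in\mathfrak a_{\mathfrak p}\cap(1+\mathfrak pA)$. By Corollary~\ref{cor:patch}(1), $\eta$ is trivial over $A_{c_{\mathfrak p}}[t]$. The elements $c$ and $c_{\mathfrak p}$ generate the unit ideal of $A$. So $\eta=\eta(0)$ by Corollary~\ref{cor:patch}(2), and $\eta(0)$ is trivial by induction.
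\end{proof}

\section{Proof of the main results}\label{sec:proof}
From now on $\Phi$ is irreducible of rank $\ell\geq2$ and $h$ is its Coxeter number, so that $0<|\hgt\beta|<h$ for all roots.

\subsection{A graded net and its filtration}
Fix $r$, and let $P_d\subseteq\ZZ[x_1,\dots,x_r]$ consist of the polynomials of degree $\leq d$ in each variable. Choose $c\geq1$ which works in Proposition~\ref{prop:serre} for all root systems of rank $\leq\ell$. Define a net $\cG$ in $\ZZ[x_1,\dots,x_r,t]$ by
\[G_\beta=\bigoplus_{d>0,\ d\equiv\hgt\beta\ (\mathrm{mod}\ h)}P_{cd}\,t^d .\]
The congruence condition removes all elements of degree zero. This is what makes Proposition~\ref{prop:serre} applicable at every cell below.

The walls $(\beta,v)\in\hgt\beta+h\ZZ$ form a translated and rescaled affine Coxeter arrangement, which triangulates $\EE$. For $v\in\EE$ let $U_v$ be generated by the $x_\beta(a)$ with $a\in G_\beta$ and $\deg_ta\leq(\beta,v)$. This is a finitely generated nilpotent group which depends only on the cell $e\ni v$, and we also denote it by $U_e$. For a simplex $u$ of $X(\Phi,\cG)$, the set $P(u)=\{v\mid u\in\B U_v\}$ is cut out by the inequalities $(\beta,v)\geq\deg_ta_\beta$, where $a_\beta$ runs over the nonzero coordinates of $u$. So it is a nonempty convex subcomplex.

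Let $\pi=\pi_1X(\Phi,\cG)$, and let $\cC$ be the total complex spanned by the $e\otimes u$ with $e\subseteq P(u)$, with coefficients in $\ZZ\pi$. It is a complex of free modules equivalent to $C(X(\Phi,\cG);\ZZ\pi)$. The \emph{support} of a chain is the union of the closed cells $e$ occurring in it.

Fix a unit vector $\xi$. It lies in the open cone
\[\Omega_\xi=\{v\in\EE\mid(\beta,v)>0\text{ for all roots $\beta$ with }(\beta,\xi)>0\}.\]
The \emph{level} of a cell $e$ is the maximum of $(\xi,-)$ on $\bar e$. It is attained on a face $e^\top$. Group the cells into \emph{packets} according to the core $f$ of $e^\top$. There are finitely many edge vectors. Hence there is $\delta>0$ such that a face of a cell of a packet lies in the same packet, or in a packet of the same level with smaller $\dim\Theta(f)$, or at a level lower by at least $\delta$. So each packet defines a subquotient $\cC_f$ of $\cC$.

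\begin{lemma}\label{lem:packet}
If $f\subseteq\Omega_\xi$, then $\cC_f$ is $\ell$-connective.
\end{lemma}
\begin{proof}
Let $v\in f$. For $\beta\in\Phi_f$ the number $(\beta,v)$ is a nonzero integer. Thus $v$ defines a positive system in $\Phi_f$, and $\xi$ is dominant for it because $v\in\Omega_\xi$. By Lemma~\ref{lem:core}, $\xi$ is full for $\Phi'_f$. Taking the coefficient of $t^{(\beta,v)}$ in each coordinate gives an epimorphism from $U_f$ onto the group $U(\bd)$ of $\Phi_f$, where $d_{\beta,s}=c\,(\beta,v)\geq c$. It induces a fibration
\[\B U_f\to X(\Phi'_f,\cP(\bd))\times X(\Phi^0_f,\cP(\bd)),\qquad u\mapsto(u',u^0).\]
The cells of the packet correspond to pairs $(e',e^0)$ of possibly empty simplices in the Coxeter complexes of $\Phi'_f$ and $\Phi^0_f$ such that $(\xi,-)$ is negative at all vertices of $e'$. Such a cell lies in $P(u)$ if and only if $u\in\B U_f$, $e'\subseteq\sigma(u')^\vee$ and $e^0\subseteq\sigma(u^0)^\vee$.

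Fix $u$. The admissible $e'$ form the empty complex if $\xi\in\sigma(u')$, and a contractible one otherwise. The admissible $e^0$ form the whole sphere if $\sigma(u^0)=0$, and a contractible complex otherwise. So $\cC_f$ is quasi-isomorphic to the pullback of $Q_\xi(\Phi'_f,\cP(\bd))\times\mathrm{pt}$, shifted by $\dim f+\rk\Phi^0_f=\ell-\rk\Phi'_f$. Apply Proposition~\ref{prop:serre}.
\end{proof}

\begin{lemma}\label{lem:push}
Given $\xi$ and $\rho,L>0$, there is $\rho'\geq\rho$ with the following property. Suppose that the ball $B(v,\rho')$ lies in $\Omega_\xi$. Let $z$ be a chain of degree $<\ell$ supported in $B(v,\rho)$, such that $\partial z$ has level at most $a=(\xi,v)-L$. Then there is a chain $w$ supported in $B(v,\rho')$ such that $z-\partial w$ has level at most $a$.
\end{lemma}
\begin{proof}
Let $\lambda>a$ be the highest level occurring in $z$. Among the packets occurring in $z$ at levels $>\max(a,\lambda-\delta)$, take those with the largest $\dim\Theta(f)$. The components of $z$ in them are cycles of the complexes $\cC_f$. By Lemma~\ref{lem:packet} they can be removed by subtracting the boundary of a chain lying in the same packets. After at most $\ell+1$ such rounds the highest level is at most $\max(a,\lambda-\delta)$. So $(\ell+1)\lceil(\rho+L)/\delta\rceil$ rounds suffice. Each round enlarges the support by at most twice the diameter of an alcove.
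\end{proof}

\begin{prop}\label{prop:graded}
The space $X(\Phi,\cG)$ is of type $\FP_{\ell-1}$.
\end{prop}
\begin{proof}
Let $|e|$ be the maximum of the norm on $\bar e$. We claim that for every $q<\ell$ and $L>0$ there is a $\ZZ\pi$-linear map $H\colon\cC_{\leq q}\to\cC_{\leq q+1}$ of degree one with two properties. First, $H$ moves supports by a bounded distance. Second, for all large $|e|$, the map $T=1-\partial H-H\partial$ sends each $e\otimes u$ to a chain supported in $B(0,|e|-L)$.

Suppose that $H$ is constructed in degrees $<q$ for the constant $L+2$. Let $x=e\otimes u$ be a basis element of degree $q$ with $|e|$ large, and choose $v\in\bar e$ with $|v|=|e|$. The chain $z=x-H\partial x$ is supported in $B(v,\rho)$ for a fixed $\rho$, and $\partial z=T\partial x$ is supported in $B(0,|v|-L-2)$. For a unit vector $\xi$ take $\rho'$ from Lemma~\ref{lem:push} for $\rho$ and $L+1$. If $v/|v|$ is close to $\xi$ and $|v|$ is large, then $B(v,\rho')\subseteq\Omega_\xi$ and
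\[\big||v'|-|v|-(\xi,v'-v)\big|\leq1\quad\text{for all }v'\in B(v,\rho').\]
The lemma then gives $w$ such that $z-\partial w$ is supported in $B(0,|v|-L)$, and we put $Hx=w$. By compactness of the unit sphere, finitely many $\xi$ serve for all large $v$. For the remaining basis elements put $Hx=0$. This proves the claim.

Take $q=\ell-1$ and $L=1$, and let $\rho$ bound the displacement of $H$. Let $\cC^s$ be the subcomplex over the cells with $|e|\leq s$. For large $s$ the map $T$ preserves $\cC^s$, and every chain of degree $<\ell$ is sent into $\cC^s$ by a power of $T$. Also $H\cC^s\subseteq\cC^{s+\rho}$. So $\cC/\cC^s\to\cC/\cC^{s+\rho}$ is zero on homology in degrees $<\ell$, with any coefficients. Hence $D(\cC/\cC^s)\to D(\cC/\cC^{s+2\rho})$ is zero on homology in these degrees. But $D(\cC^s)$ is acyclic for every $s$, because $\cC^s$ is built from finitely many spaces $\B U_e$ of finite type. So this map is a quasi-isomorphism between two copies of $D(\cC)$, and $D(\cC)$ is $\ell$-connective.
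\end{proof}

\subsection{Passage to finitely generated rings}
\begin{proof}[Proof of Theorem~\ref{thm:vol}]
We may assume $R\neq0$. Adjoin a unit to form the Noetherian ring $R^+=\ZZ\oplus R$. It has a free simplicial resolution $S^+_\bullet\to R^+$ by polynomial rings over $\ZZ$ with finitely many variables in each degree~\cite{An}. Let $S_\bullet$ be the kernel of $S^+_\bullet\to\ZZ$. After a shift of variables, $S_p$ is the ring of polynomials without constant term. The map $S_\bullet\to R$ is a weak equivalence, hence so are the maps $U_\sigma(S_\bullet)\to U_\sigma(R)$ and $|X(\Phi,S_\bullet)|\to X(\Phi,R)$. For a family of local systems on $X(\Phi,R)$ we obtain a spectral sequence
\[E^1_{pq}=H_qD(X(\Phi,S_p))\Rightarrow H_{p+q}D(X(\Phi,R)).\]

Lift the unit of $R$ to $z\in S_0$, and denote its degeneracies by the same letter. Multiplication by $z^h$ is injective, so $\ZZ\oplus z^hS_\bullet\to R^+$ is a trivial fibration. As $S^+_\bullet$ is free, there is a map of simplicial rings $\theta\colon S_\bullet\to z^hS_\bullet$ over $R$. Following it by a torus conjugation, we obtain an endomorphism $\vartheta$ of $X(\Phi,S_\bullet)$ over $X(\Phi,R)$:
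\[\vartheta(x_\beta(a))=x_\beta\big(z^{\hgt\beta}\,\theta(a)\big).\]

In each simplicial degree $\vartheta$ factors through a space $X(\Phi,\cG)$. Indeed, let $x_1,\dots,x_r$ be the variables of $S_p$ and write $\theta(x_s)=z^hy_s$. The first map is
\[x_\beta(a)\mapsto x_\beta\big(t^{\hgt\beta}\,a(t^hx_1,\dots,t^hx_r)\big).\]
It lands in $\cG$, because a monomial of degree $m\geq1$ is multiplied by $t^d$ with $d=hm+\hgt\beta\geq m$. The second map substitutes $y_s$ for $x_s$ and $z$ for $t$. It lands in $S_p$, because all elements of $\cG$ are divisible by $t$.

By Proposition~\ref{prop:graded}, $\vartheta$ is zero on $E^1_{pq}$ for $q<\ell$. So it is nilpotent on the abutment in degrees $<\ell$. It is also the identity there. Thus $X(\Phi,R)$ is of type $\FP_{\ell-1}$.

For $\ell=2$ this says that the fundamental group is finitely generated, as required. For $\ell\geq3$ the group $\St(\Phi,R)$ is finitely presented~\cite{RS,Sp}. A space of type $\FP_m$ with finitely presented fundamental group has finite $m$-skeleton up to homotopy~\cite{Wa}.
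\end{proof}

\begin{corollary}\label{cor:crit}
Let $R$ be a finitely generated ring and $m\leq\ell-1$. If the abelian groups $H_q(V(\Phi,R);\ZZ)$, $q<m$, are finitely generated, then $\E(\Phi,R)$ is of type $\F_m$.
\end{corollary}
\begin{proof}
The group is of type $\FP_m$ by Theorem~\ref{thm:vol} and Lemma~\ref{lem:cover}. If $m\geq2$, it is also finitely presented, being the quotient of $\St(\Phi,R)$ by the finitely generated central subgroup $\K_2(\Phi,R)=H_1(V(\Phi,R);\ZZ)$.
\end{proof}

\subsection{Universal lattices}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $R=\cO[x_1,\dots,x_k]$. We have $\mathrm{SK}_1(\cO)=1$ by~\cite{BMS}, so $\SL_n(R)=\E_n(R)$ by Theorem~\ref{thm:monic}. The groups $\K_i(R)\cong\K_i(\cO)$ are finitely generated by Quillen's theorems~\cite{Qu}. Since $V_\infty(R)$ is a connected loop space, its homology groups are finitely generated. By Proposition~\ref{prop:early} so are the groups $H_q(V_n(R);\ZZ)$ for $q<n-2$. Corollary~\ref{cor:crit} with $\Phi=\mathsf A_{n-1}$ shows that $\SL_n(R)$ is of type $\F_{n-2}$.

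For $k\geq1$ the group $\SL_n(\cO[x_1])$ is a retract of $\SL_n(R)$, and the property $\FP_{n-1}$ passes to retracts. It fails for $\cO=\ZZ$ by~\cite{BMW} and for finite fields by~\cite{BW07}.
\end{proof}

\end{document}
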